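\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=.8cm,label=\roman*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bsum}{\mathbin{\natural}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\begin{center}\LARGE{Torsion in arbitrary finite covers of the moduli space of curves}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every subgroup of moderate index in the mapping class group $\Gamma_g$ contains periodic elements of many prime orders. No congruence hypothesis is made on the subgroup. It follows that the least index of a torsion-free subgroup of $\Gamma_g$ is $\exp((c_0+o(1))g^{3/2})$, where $c_0=8\sqrt{2-2^{3/4}}$. For a prime $p\geq 5$ and large $g\not\equiv 1 \bmod p$, we find the exact least index of a subgroup without $p$-torsion, and all the subgroups which attain it.
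\end{abstract}

\section{Introduction}

Wall \cite{Wall} defined the \emph{orbifold Euler characteristic} of a group by passing to a torsion-free subgroup of finite index and dividing by the index. Its denominator therefore divides the index of every such subgroup. Serre \cite{Serre} and Brown \cite[Chapter IX]{Brown} explained this denominator in terms of finite subgroups. Patchkoria \cite{Pat} recently refined Brown's congruences and applied them to the mapping class group $\Gamma_g$ of a closed oriented surface $\Sigma$ of genus $g$, for which
\[\chi_{\mathrm{orb}}(\Gamma_g)=\frac{B_{2g}}{2g(2g-2)}\]
by Harer and Zagier \cite{HZ}. These results describe the torsion which a finite cover of the moduli space $\mathcal{M}_g$ has to remove in order to be a manifold. They leave open how large the cover has to be.

Let $I(g)$ be the least index of a torsion-free subgroup of $\Gamma_g$. This is the least degree of an orbifold cover of $\mathcal M_g$ which is a manifold. The level $3$ subgroup is torsion-free \cite[Chapter 6]{FM}, so that $I(g)\leq |Sp_{2g}(\F_3)|$, which is about $3^{2g^2+g}$. In the other direction, Berrick, Gebhardt and Paris \cite{BGP} showed that for $g\geq3$ every proper subgroup has index at least $2^{g-1}(2^g-1)$. Divisibility by the orders of finite subgroups cannot give more than $\exp(O(g\log g))$, by Minkowski's bound. For related problems on subgroups of $\Gamma_g$ see \cite[Section 2]{Farb}. Our first main result shows that the truth lies strictly between these bounds.

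\begin{theoremA}\label{A} As $g\to\infty$, we have
\[\log I(g)=(c_0+o(1))\,g^{3/2},\qquad c_0=8\sqrt{2-2^{3/4}}=4.51\ldots\]
\end{theoremA}

The congruences of Brown and Patchkoria concern one prime at a time. The corresponding $p$-local question has an exact answer.

\begin{theoremA}\label{B} There is a constant $C$ with the following property. Let $p\geq 5$ be a prime, let $g\geq Cp^2$, and suppose $g\not\equiv 1\bmod p$. Then every subgroup of $\Gamma_g$ without elements of order $p$ has index at least
\[p^{2g-2}\cdot\frac{p^{2g}-1}{p^2-1}.\]
This index is attained by the stabilizers of the nondegenerate planes in $H^1(\Sigma;\F_p)$, and by no other such subgroups.
\end{theoremA}

The upper bounds in both theorems come from linear algebra. The substance is in the lower bounds, which apply to \emph{all} subgroups of finite index. They rest on the following analogue of Cauchy's theorem. We write $\Omega(q)$ for the number of prime factors of $q$, counted with multiplicity.

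\begin{theoremA}\label{C} There are constants $\varepsilon>0$ and $C$ with the following property. Let $g\geq C$ and let $H\leq\Gamma_g$ have index $N\leq\exp(\varepsilon g^2)$. Then there is a positive integer $q$ with
\[q\leq N^{6/g}\qquad\text{and}\qquad q^{\,2g-3\Omega(q)-60}\leq N\]
such that $H$ contains an element of order $p$ whenever $p\geq 5$ is prime, $p\nmid g-1$, $p^2\nmid q$, and the Riemann-Hurwitz equation
\begin{equation}\label{RH}2g-2=p(2h-2)+s(p-1)\end{equation}
has an integer solution with $s\geq 4$ and $h>\Omega(q)$.
\end{theoremA}

\subsection*{Method}

An entropy argument shows that $H$ contains many elements $T_aT_b^{-1}$, where $T_a$ and $T_b$ are Dehn twists in curves meeting once. From these we construct a homomorphism $\rho$ from the fundamental group of the unit tangent bundle of $\Sigma$ to a small finite group. Up to index $24$, the subgroup $H$ contains the group generated by the twists in nonseparating curves killed by $\rho$. Finally, we write the deck transformation of a cyclic branched cover as a product of such twists.

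The main external inputs are the theorems of Calderon and Salter \cite{CS} and Randal-Williams \cite{RW} on framed mapping class groups, and Livingston's stable classification of finite covers \cite{Liv,DT}. Several smaller ideas are also borrowed. The commutator in Lemma \ref{plumb} is modelled on Bochert's argument for permutation groups \cite[Section 3.3]{DM}. Entropy increments are used as in \cite{KV}, random subproducts as in \cite{BCFLS}, and the passage from an almost invariant measure to a subgroup goes back to \cite{Fou}. Half-twists in surface braid groups were used to generate monodromy groups by Banerjee and Salter \cite{BS}.

\begin{remark*} We do not compute $\varepsilon$ and $C$, and we do not treat the cases of Theorem \ref{B} with $p\leq3$ or $g\equiv1\bmod p$. Below, $C$ denotes absolute constants which may change from one statement to the next.
\end{remark*}

\section{Preliminaries}

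Surfaces are compact, connected and oriented, subsurfaces have nonempty boundary, and curves are simple and closed. A \emph{block} is a surface with one boundary component, and a \emph{handle} is a block of genus one. If two disjoint subsurfaces are joined by an arc, then $F\bsum F'$ denotes a neighbourhood of the union. We write $\Gamma(F)$ for the mapping class group of $F$ relative to the boundary. For $F\subset\Sigma$ we use the same notation for its image in $\Gamma_g$. Standard facts on mapping class groups can be found in \cite{FM}.

Let $UF$ be the unit tangent bundle, $\zeta\in\pi_1(UF)$ the central class of the fibre, and $\tilde c$ the tangent lift of an oriented curve $c$. The twist $T_c$ changes a loop in $UF$ by inserting $\tilde c^{\pm1}$ at each crossing with $c$. A \emph{framing mod $r$} is a homomorphism $\varphi:\pi_1(UF)\to\Z/r$ with $\varphi(\zeta)=1$, and $\varphi(\tilde c)$ is the \emph{winding number} of $c$. For $r=0$ we speak of a \emph{framing}. This is a homotopy class of nowhere zero vector fields, and $\Gamma(F,\varphi)$ denotes the group of mapping classes preserving such a vector field up to homotopy relative to $\partial F$. It does not depend on the vector field chosen. A curve is \emph{admissible} if it is nonseparating and has winding number zero. Framings of $F$ and $F'$ determine a framing of $F\bsum F'$.

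\begin{defn} Fix $14$ curves, any two meeting at most once, whose intersection graph is the tree with one trivalent vertex and arms of lengths $1$, $2$ and $10$. This tree has a unique perfect matching, so a regular neighbourhood of the curves has unimodular intersection form and is a block of genus $7$. We give it the framing for which the $14$ curves are admissible. An embedded copy of this framed block is called an \emph{anchor}.
\end{defn}

\begin{theorem}\label{input}\leavevmode
\begin{enumerate}
\item \textup{\cite[Theorem B]{CS}} Let the framed surface $(F,\varphi)$ be obtained from an anchor by attaching bands one after another. For each band choose an admissible curve which runs through it once and otherwise lies in the part of $F$ constructed earlier. Then $\Gamma(F,\varphi)$ is generated by the twists in these curves and in the curves of the anchor.
\item \textup{\cite[Section 1.1]{RW}} For an anchor $(S,\varphi)$, the abelianization of $\Gamma(S,\varphi)$ is $\Z/24$.
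\item \textup{\cite[Theorem 2.9]{RW}} On a block $F$ of genus at least $2$, the framings mod $r$ form one $\Gamma(F)$-orbit if $r$ is odd. If $r\geq 0$ is even, they form two orbits, distinguished by the Arf invariant.
\end{enumerate}
\end{theorem}

By Part iii), in a block of genus at least $2$ every residue is the winding number of a nonseparating curve. Taking band sums with such curves, we see that the curves required in Part i) always exist.

Let $R$ be a block. Let $R^\circ$ be obtained by attaching a collar to $R$ and removing a disc with boundary $c$ from the collar. Pushing the disc defines a homomorphism
\[P:\pi_1(UR)\to\Gamma(R^\circ),\]
with a suitable convention for composing loops. It is injective in genus at least $2$, and satisfies $P(\zeta)=T_c^{\pm1}$ and $fP(w)f^{-1}=P(f(w))$ for $f\in\Gamma(R)$. Suppose that $(A,\varphi)$ is a framed subsurface containing the disc, and that $w\in\pi_1(UA)$ has $\varphi(w)=0$. Then the disc moves parallel to the vector field, so $P(w)$ preserves the framing of $A\cap R^\circ$ relative to the boundary.

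Next let $W$ be a surface with $k\geq2$ marked points and let $B_k(W)$ be its braid group. The half-twists generate the kernel of $B_k(W)\to H_1(W)$. This kernel is transitive on arcs from a given boundary point to a marked point, and for $k\geq3$ on arcs joining two marked points. Indeed, $B_k(W)$ is transitive, and the stabilizer of an arc maps onto $H_1(W)$ by moving a spare point. The next lemma is known (compare \cite{Cop,BS}), and we include a short proof.

\begin{lemma}\label{braid} Let $k\geq3$. Suppose $W$ is obtained from a disc $D$ containing the marked points by attaching disjoint bands, and possibly a disc. Then the group generated by all half-twists is generated by $B_k(D)$ and, for each band, one half-twist whose arc runs once through that band and otherwise lies in $D$.
\end{lemma}

\begin{proof} All the arcs allowed for a given band are equivalent under $B_k(D)$. For one band the lemma is the standard description of the annular braid group \cite{KP}. In general, let $A_i$ be the braid group of the union of $D$ and the $i$-th band, and let $K_i$ be the kernel of $A_i\to\Z$. For $j\neq i$, a spare point can be pushed through the $i$-th band without meeting the arc chosen for the $j$-th band. This gives a generator of $A_i/K_i$ commuting with the $j$-th half-twist. Hence $A_i$ normalizes the group generated by all the $K_j$. The $A_i$ generate $B_k(W)$, so this group is normal and contains every half-twist.
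\end{proof}

\section{An entropy argument}

A \emph{reservoir} for a curve $c$ is a block $R$ disjoint from $c$, together with an arc joining $R$ to $c$. It determines a copy of $R^\circ$ with $c$ as a boundary curve. Let $\gamma$ be a nonseparating simple loop in $R$ based at the end of the arc. The band sum $c_\gamma$ of $c$ and $\gamma$ is called a \emph{modification} of $c$. The element $t\in\pi_1(UR)$ with
\[P(t)=T_{c_\gamma}T_\gamma^{-1}T_c^{-1}\]
is a lift of $\gamma^{\pm1}$, and we call it a \emph{letter}. The group $\Gamma(R)$ is transitive on letters.

Write $R=R_1\bsum\cdots\bsum R_n$ as a sum of handles. If they are numbered in the appropriate direction, then the following holds.
\begin{enumerate}[label=(L\arabic*),leftmargin=1.1cm]
\item Let $t$ be a letter in $R_1\bsum\cdots\bsum R_i$ and put $R'=R_{i+1}\bsum\cdots\bsum R_n$. Then $tt'$ is a letter for every letter $t'$ in $R'$. Moreover, conjugation by $t$ agrees on $\pi_1(UR')$ with the action of an element of $\Gamma(R)$.
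\item The element $\zeta$ is a product of a bounded number of letters in $R_{n-1}\bsum R_n$ and their inverses.
\end{enumerate}
Both parts of (L1) are lantern relations. For the first, use the four-holed sphere surrounding $c$ and the loops of $t$ and $t'$. For the second, replace the loop of $t'$ by $\partial R'$, and note that the twist surrounding $c$ and $R'$ commutes with $P(\pi_1(UR'))$. For (L2), the letters in a block of genus $2$ generate an invariant subgroup mapping onto the fundamental group. If it did not contain $\zeta$, there would be an invariant framing mod $r$ for some $r\neq1$. This is impossible, since nonseparating curves form one orbit and take all winding numbers.

Let $X$ be a finite set with an action of $\pi_1(UR)\rtimes\Gamma(R)$, and let $\kappa$ be a $\Gamma(R)$-invariant function on $X$. We give $X$ the uniform measure. Fix a letter $t_i$ in each $R_i$. For an interval $I$ let
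\[u_I=\prod_{i\in I}t_i^{\epsilon_i},\]
where the $\epsilon_i\in\{0,1\}$ are uniform and independent. By (L1), $u_I$ is trivial or a letter. Let $\nu^I_x$ be the law of $\kappa(u_Ix)$ for fixed $x$. The mean over $x$ of its Shannon entropy depends only on $k=|I|$, because $\Gamma(R)$ is transitive on increasing $k$-tuples of the $t_i$. We denote it by $E(k)$. Distances between laws are measured in total variation.

\begin{lemma}\label{entropy} For every $\delta>0$ there is $\eta>0$ with the following property. Suppose $n\geq1/\eta$ and $E(k)\leq\eta n$ for all $k$. Then there are intervals $I<J$ in $(n/2,n-2]$, of equal length $k\in[n/10,n/5]$, such that each of the following has mean at most $\delta$:
\begin{enumerate}
\item the distance between $\nu_x^J$ and the law of $\kappa(tu_Jx)$, for any fixed letter $t$ in the handles to the left of $J$;
\item the distance between $\nu^I_x$ and $\nu_x^J$;
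\item the distance between $\nu^I_{v\zeta^{\pm1}x}$ and $\nu_x^J$, where $v=\prod_{j\in J}t_j$.
\end{enumerate}
\end{lemma}

\begin{proof} Pinsker's inequality gives
\[\Ent\Big(\frac{\nu+\nu'}2\Big)-\frac{\Ent(\nu)+\Ent(\nu')}{2}\geq\frac12\|\nu-\nu'\|^2.\]
Let $K$ be an interval of length $k$, and let $t$ be the next $t_i$ on its right. Enlarging $K$ by $t$ replaces $\nu_x^K$ by the average of $\nu_x^K$ and $\nu^K_{tx}$. Both have mean entropy $E(k)$. Hence $E(k+1)\geq E(k)$, and their mean distance is at most
\[\delta_k=\sqrt{2(E(k+1)-E(k))}.\]
Now let $t$ be the next $t_i$ on the left. By (L1) there is $f\in\Gamma(R)$ with $tu_K=fu_Kf^{-1}t$ for all values of $u_K$. So the law of $\kappa(tu_Kx)$ is $\nu^K_{f^{-1}tx}$, and it also has mean entropy $E(k)$. By the same inequality its mean distance from $\nu_x^K$ is at most $\delta_k$. Applying mapping classes supported on one side of $K$, we obtain these two estimates for every letter to the right of $K$ and every letter to the left of $K$, respectively.

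Choose $k\in[n/10,n/5]$ with $E(k+1)-E(k)\leq20\eta$, and any $I<J$ as in the statement. Part i) is now proved. The law of $\kappa(u_Iu_Jx)$ is within mean distance $\delta_k$ of both $\nu_x^I$ and $\nu_x^J$, which gives ii). By (L2), $v\zeta^{\pm1}$ is a bounded product of letters to the right of $I$ and their inverses. Since the action preserves the measure, iii) follows from ii) and the triangle inequality.
\end{proof}

\begin{prop}\label{collision} For every $\delta>0$ there is $\eta>0$ with the following property. If $n\geq1/\eta$ and $E(k)\leq\eta n$ for all $k$, then there is a list of at most $2^n$ modifications of $c$ such that, for a proportion at least $1-\delta$ of the points $x\in X$, some $c'$ in the list satisfies $\kappa(T_{c'}x)=\kappa(x)$.
\end{prop}

\begin{proof} Apply Lemma \ref{entropy} iii) with $\delta/2$, identifying $\zeta^{\pm1}$ with $T_c$. With probability at least $1-\delta/2-2^{-k}$ over $(x,u_J)$, we have $u_J\neq v$ and $\kappa(u_Jx)=\kappa(u_IvT_cx)$ for some value of $u_I$. The point $y=u_Jx$ is uniformly distributed, and $\kappa(tT_cy)=\kappa(y)$ for $t=u_Ivu_J^{-1}$.

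The element $vu_J^{-1}$ is built, starting at the right end of $J$, by the operations $w\mapsto t_jw$ and $w\mapsto t_jwt_j^{-1}$. It is nontrivial, so by (L1) it is a letter, and so is $t$. If $c_\gamma$ is the corresponding modification, then
\[\kappa(tT_cy)=\kappa(T_\gamma^{-1}T_{c_\gamma}y)=\kappa(T_{c_\gamma}y).\]
There are at most $4^k\leq2^n$ possibilities for $t$.
\end{proof}

\begin{prop}\label{pass} Let $\delta>0$ and $0<\theta<1/2$. Suppose $g$ is sufficiently large and $X$ is a finite $\Gamma_g$-set with $(\log|X|)/g^2$ sufficiently small. Then there is $n\leq\theta g$ with the following property. Every nonseparating curve $c$ with a reservoir $R$ of genus $n$ has a list of at most $2^n$ modifications such that, for a proportion at least $1-\delta$ of the points $x$, some $c'$ in the list satisfies
\begin{equation}\label{passes}T_{c'}x\in\Gamma(R)x.\end{equation}
\end{prop}

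\begin{proof} Let $a(n)$ be the mean of $\log|\Gamma(R)x|$ for a block $R$ of genus $n$. It is nondecreasing and at most $\log|X|$. Hence $a(n+1)-a(n)\leq3(\log|X|)/(\theta g)$ for some $n\in[\theta g/2,\theta g]$. Let $\kappa(x)$ be the orbit $\Gamma(R)x$. Then $E(k)$ is at most the conditional entropy of $\kappa(x)$ given $\Gamma(R^\circ)x$, which is the mean of $\log(|\Gamma(R^\circ)x|/|\Gamma(R)x|)$. Since $R^\circ$ lies in a block of genus $n+1$, this is at most $a(n+1)-a(n)$. Now apply Proposition \ref{collision}.
\end{proof}

The unknown element of $\Gamma(R)$ in \eqref{passes} can be removed by a commutator.

\begin{lemma}\label{plumb} Let $a$ and $b$ be curves meeting once. Let $R$ and $R'$ be disjoint blocks with $R\cap b=R'\cap a=\emptyset$. If $T_ax\in\Gamma(R)x$ and $T_bx\in\Gamma(R')x$, then $T_a^{-1}x=T_b^{-1}x$.
\end{lemma}

\begin{proof} There are $f\in\Gamma(R)$ and $f'\in\Gamma(R')$ such that $T_a^{-1}f$ and $T_b^{-1}f'$ fix $x$. Their commutator is $T_a^{-1}T_b^{-1}T_aT_b$, which equals $T_bT_a^{-1}$ by the braid relation.
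\end{proof}

\section{Homomorphisms to finite groups}

Let $\rho$ be a homomorphism from $\pi_1(UW)$ onto a finite group $Q$. We write $r$ for the order of the central element $\rho(\zeta)$, and put $\bar Q=Q/\langle\rho(\zeta)\rangle$ and $q=|\bar Q|$. Let $\bar\rho:\pi_1(W)\to\bar Q$ be the induced map. A framed subsurface $(F,\varphi)$ is \emph{compatible} with $\rho$ if $\rho(w)=\rho(\zeta)^{\varphi(w)}$ for all $w\in\pi_1(UF)$. We denote by $\T(\rho)$ the group generated by the twists in nonseparating curves $c$ with $\rho(\tilde c)=1$.

For $W=\Sigma$, let $[\bar\rho]\in H_2(\bar Q;\Z)$ be the image of the fundamental class. The homomorphism $H_2(\bar Q;\Z)\to\langle\rho(\zeta)\rangle$ defined by the central extension sends it to $\rho(\zeta)^{\pm(2g-2)}$. Hence
\begin{equation}\label{order}r\ \text{ divides }\ (2g-2)\cdot\operatorname{ord}[\bar\rho],\qquad\text{and so}\qquad|Q|\leq2gq^2.\end{equation}

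\begin{lemma}\label{anchors} If $W$ is a block of genus $m\geq C\log(2|Q|)$, then it contains an anchor compatible with $\rho$. It also contains at least $m-C\log(2q)$ disjoint handles on which $\bar\rho$ is trivial.
\end{lemma}

\begin{proof} Let $X$ be the $\Gamma(W)$-orbit of $\rho$. Choose an anchor, and disjoint reservoirs for its $14$ curves. For such a curve $c$, let $\kappa$ be evaluation on a loop in $UW$ which crosses $c$ once and avoids the reservoir of $c$ and its arc. Then $E(k)\leq\log|Q|$, and $\kappa(T_{c'}x)=\kappa(x)$ says that $x$ kills $\tilde c'$. By Proposition \ref{collision} with $\delta=1/15$, some $x\in X$ kills modifications of all $14$ curves. These span an anchor compatible with $x$, and a translate of it is compatible with $\rho$. For the second claim, apply the first to $\bar\rho$, split off a trivial handle, and repeat.
\end{proof}

In the next lemma and below, random mapping classes are taken with respect to Haar measure on the profinite completion. All events considered depend only on a finite quotient.

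\begin{lemma}\label{subgroup} There is $\eta_0>0$ with the following property. Let $R$ be a block of genus $n\geq1/\eta_0$, let $t$ be a letter, and let $\sigma$ be a homomorphism from $\pi_1(R)$ to a finite group $Q$. Suppose $M\subset Q$ has $\log|M|\leq\eta_0n$, and $\sigma(f(t))\in M$ with probability at least $1-\eta_0$ for random $f\in\Gamma(R)$. Then $R$ contains a block of genus $\lfloor n/2\rfloor$ on which the image of $\sigma$ has order at most $2|M|$.
\end{lemma}

\begin{proof} Let $X$ be the set of pairs $(\sigma',z)$, with $\sigma'$ in the orbit of $\sigma$ and $z\in Q$. Let $\Gamma(R)$ act on the first entry, let a loop $w$ act by $(\sigma',z)\mapsto(\sigma',\sigma'(w)z)$, and put $\kappa(\sigma',z)=z$. Splitting according to whether $\sigma'(u_I)\in M\cup\{1\}$ gives
\[E(k)\leq\log2+\log(|M|+1)+\eta_0n\log 2.\]
So for small $\eta_0$, Lemma \ref{entropy} applies with $\delta$ as small as we like.

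For given $\sigma'$, let $\nu$ be the law of $\sigma'(u_J)$, and put
\[d(z)=\|z\nu-\nu\|,\qquad A=\{z\mid d(z)\leq0.1\}.\]
Choose letters $t_i'$ such that $t_i$ and $t_i'$ generate $\pi_1(R_i)$. By Parts i) and ii) of Lemma \ref{entropy} and Markov's inequality, there is a $\sigma'$ with the following properties. We have $\nu(M)\geq0.9$ and $\nu(A)\geq0.8$. Moreover, $\sigma'$ maps into $A$ more than half of the subproducts of $(t_i)_{i\leq n/2}$, and more than half of those of $(t_i')_{i\leq n/2}$.

The function $d$ is symmetric and subadditive. If $d(z)\leq0.5$, then $\nu(zA)\geq0.3$, so $zA$ meets $A$, and $d(z)\leq0.2$. Therefore $Q_0=\{z\mid d(z)\leq0.2\}$ is a subgroup. Since $\nu(zM)\geq0.7$ on $Q_0$ and $\sum_z\nu(zM)=|M|$, we have $|Q_0|\leq2|M|$. If some term of a sequence lies outside a subgroup, then so do at least half of its subproducts, as one sees by varying the exponent of the last such term. Hence $\sigma'$ maps the first $\lfloor n/2\rfloor$ handles into $Q_0$.
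\end{proof}

\begin{lemma}\label{connected} Let $g\geq8$. Suppose a family of blocks of genus at most $g/2$ in $\Sigma$ has a member inside every block of genus $m=\lfloor g/4\rfloor$. Then any two members are joined, up to isotopy, by a chain of members in which consecutive terms are disjoint.
\end{lemma}

\begin{proof} Each member is disjoint from a block of genus $m$, so it suffices to treat the family of all blocks of genus $m$. We argue as in \cite{Put}. The group $\Gamma_g$ is transitive on this family. Let $W$ consist of the first $m$ standard handles and $W'$ of the last $m$. Each Lickorish generator $T$ fixes $W$ or $W'$. Hence $T^{\pm1}W$ is joined to $W$ by a chain of length at most two.
\end{proof}

\begin{prop}\label{classification} Let $\bar Q$ be a finite group of order $q$ and let $\xi\in H_2(\bar Q;\Z)$.
\begin{enumerate}
\item The class $\xi$ is represented by an epimorphism from the closed surface group of genus $\Omega(q)$.
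\item For $g\geq C\log(2q)$, the kernels of the epimorphisms $\pi_1(\Sigma)\to\bar Q$ of class $\xi$ form one $\Gamma_g$-orbit, of size at least $q^{2g-3\Omega(q)-3}$.
\end{enumerate}
\end{prop}

\begin{proof} i) The Sylow subgroups, one for each prime, generate $\bar Q$, and their second homology groups generate $H_2(\bar Q)$. Taking connected sums, we may assume that $q$ is a prime power. Let $Z=\langle z\rangle$ be central of prime order, and consider Ganea's exact sequence
\[Z\otimes H_1(\bar Q)\to H_2(\bar Q)\to H_2(\bar Q/Z)\to Z.\]
By induction, the image of $\xi$ is represented by an epimorphism onto $\bar Q/Z$ in genus $\Omega(q)-1$. It lifts to $\bar Q$, because its obstruction in $Z$ vanishes. The class of the lift differs from $\xi$ by the image of some $z\otimes a$. We add a torus with holonomies $z$ and $a$.

ii) By Livingston's theorem \cite{Liv}, \cite[Theorem 6.18]{DT}, two epimorphisms of the same class become equivalent under homeomorphisms and $\Aut(\bar Q)$ after adding trivial handles. Two disjoint trivial handles are interchanged by a mapping class preserving the epimorphism. By Lemmas \ref{anchors} and \ref{connected}, the stabilizer of an epimorphism is thus transitive on its trivial handles in every genus at least $g$. So the added handles can be cancelled one at a time.

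For the count, put $m=\lfloor(g-\Omega(q))/2\rfloor$. By Cauchy-Schwarz, at least $q^{4m-1}$ pairs of $2m$-tuples in $\bar Q$ have equal products of commutators. They give as many homomorphisms from the closed surface group of genus $2m$. By i), each can be completed to an epimorphism of genus $g$ and class $\xi$. Finally, $|\Aut(\bar Q)|\leq q^{\Omega(q)}$.
\end{proof}

\section{Dehn twists in subgroups of small index}

This section is devoted to the proof of the following result.

\begin{theorem}\label{structure} There are $\varepsilon>0$ and $C$ with the following property. Let $g\geq C$ and let $H\leq\Gamma_g$ have index $N\leq\exp(\varepsilon g^2)$. Then there is a homomorphism $\rho$ from $\pi_1(U\Sigma)$ onto a finite group such that:
\begin{enumerate}
\item $q\leq N^{6/g}$ and $q^{2g-3\Omega(q)-60}\leq N$;
\item $H\cap\T(\rho)$ is normal in $\T(\rho)$, with cyclic quotient of order dividing $24$;
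\item if $\bar Q$ is elementary abelian, then $H$ preserves the kernel of $\bar\rho$.
\end{enumerate}
\end{theorem}

Put $X=\Gamma_g/H$. We may replace $H$ by the stabilizer of any point of $X$. Fix sufficiently small absolute constants $\delta$ and $\theta$. Then take $\varepsilon$ small and $g$ large, and let $n\leq\theta g$ be given by Proposition \ref{pass}. We say that a curve with a reservoir of genus $n$ \emph{passes} at $x$ if some modification in its list satisfies \eqref{passes}.

\subsection*{Choice of a point}

Cut $\Sigma$ into blocks $\Sigma^+$ and $\Sigma^-$ of genus at least $\lfloor g/2\rfloor$. In each of them choose four anchors, a reservoir of genus $n$ for every anchor curve, and a spare block $R^\pm$ of genus $n$, all mutually disjoint. An anchor together with its reservoirs and their arcs is called a \emph{station}. Number the stations in each half from $0$ to $3$. In each station fix a short arc across the anchor which meets one anchor curve once and misses the other curves and the reservoir arcs. We call it the \emph{crosscut}, and one of its endpoints the \emph{port}.

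Choose an arc in $\Sigma$, the \emph{spine}, which avoids $R^\pm$, crosses $\partial\Sigma^+$ once, and touches the eight stations exactly at their ports, all from the same side. Let $D^\pm$ be a thin strip along the other side of its part in $\Sigma^\pm$. We regard each half as a small disc, at the point where the spine enters it, with standard bands $\alpha_1,\beta_1,\alpha_2,\beta_2,\dots$ attached. For a nonempty set $I$ of indices, let $\alpha_I$ be the band running successively through the $\alpha_i$ with $i\in I$, and define $\beta_I$ similarly.

An arc joining two ports can be closed up to a curve using the two crosscuts and a return arc outside the two stations. We attach a spare block to the return arc as a reservoir, so that modifications do not move the original arc. We call the result a \emph{test curve} for that arc. We use the following curves.
\begin{enumerate}[label=(T\arabic*),leftmargin=1.1cm]
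\item Test curves for the seven arcs of the spine between consecutive ports.
\item For each sign and each band $\alpha_I$ or $\beta_I$ of $\Sigma^\mp$, a test curve with reservoir $R^\pm$ for an arc which joins ports $1$ and $2$ in $\Sigma^\pm$ by running along $D^\pm$ and once through this band. These form four families.
\item The curves $f(b)$ for $f\in\Gamma(\Sigma^+)$, with reservoir $R^-$. Here $b$ is a fixed curve which meets $\Sigma^+$ in the loop of a letter $t$. It meets the union of the stations in $\Sigma^-$ and the part of the spine between them in exactly one crosscut.
\end{enumerate}
Each of these curves passes with probability at least $1-\delta$. By Markov's inequality, there is a point $x$ at which all anchor curves and all curves in (T1) pass, fewer than a quarter of the curves in each family of (T2) fail, and $f(b)$ passes for a set of $f$ of measure at least $1-\eta_0$.

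Fix this $x$ and let $H$ be its stabilizer. Replace each passing curve by a modification satisfying \eqref{passes}. The modified anchor curves span anchors $S_i^\pm$, which still contain the crosscuts. By Lemma \ref{plumb}, the point $T_c^{-1}x$ is the same for all the modified curves $c$.

Fix a curve $e$ of $S_1^-$ and put $O=\langle T_e\rangle x$. Let $G$ be the group of mapping classes which preserve $O$ and act on it as a power of $T_e$. It has finite index in $\Gamma_g$. Suppose $c$ and $c'$ are disjoint, $T_c^{-1}x=T_{c'}^{-1}x$, and $T_{c'}$ acts on $O$ as $T_e$ does. Then so does $T_c$, since the two twists commute. It follows that the twists in all the modified curves lie in $G$.

\begin{defn} A framed subsurface $(F,\varphi)$ of $\Sigma$ is \emph{flat} if $\Gamma(F,\varphi)\subset G$.
\end{defn}

Subsurfaces of flat surfaces are flat, and $G$ permutes the flat subsurfaces. By Theorem \ref{input} i), the eight anchors are flat, and so is the sum of two of them along any arc whose test curve passes. By Theorem \ref{input} ii), $|O|$ divides $24$. Thus
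\begin{equation}\label{24}G\cap H\ \text{ is normal in $G$, with cyclic quotient of order dividing }24.\end{equation}

\begin{lemma}\label{glue} Let $F$ be flat and contain an anchor $S$ as a framed subsurface. Let $A$ be a framed subsurface disjoint from $F$ and joined to it by an arc. Prolong this arc inside $F$ to $S$. If $S\bsum A$ is flat, then so is $F\bsum A$.
\end{lemma}

\begin{proof} The surface $F\bsum A$ is obtained from $F$ by attaching the bands of $A$. For each of these bands, the curve in Theorem \ref{input} i) can be chosen in $S\bsum A$.
\end{proof}

In particular, the sum of all eight anchors along the spine is flat. Write $S_i=S_i^-$. Let $S^*=S_0\bsum S_1\bsum S_2\bsum S_3$ be the sum along the spine, which has genus $28$, and let $\Sigma_1$ be the complementary block.

If we collapse some of the anchors to marked points, then every braid lifts to a mapping class permuting these anchors. The lift is unique up to boundary twists of anchors, and these lie in $G$. So it makes sense to say that a braid lies in $G$. A half-twist lies in $G$ if the sum of the two anchors along its arc is flat, since it preserves the framing of that sum.

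\begin{lemma}\label{halftwists} All half-twists of $S_1,S_2,S_3$ in $\Sigma$ lie in $G$. The sum of two of these anchors along any arc avoiding the third is flat.
\end{lemma}

\begin{proof} Call a band \emph{good} if its half-twist, as in Lemma \ref{braid}, lies in $G$. Suppose $j$ is larger than all elements of $I$. If two of $\alpha_I$, $\alpha_j$, $\alpha_{I\cup\{j\}}$ are good, then so is the third. Indeed, their arcs can be chosen as the sides of a triangle with vertices $S_1,S_2,S_3$, and each of the three half-twists is then in the group generated by the other two. If some $\alpha_j$ were bad, taking the largest such $j$ would show that at least half of the $\alpha_I$ are bad. This contradicts the choice of $x$. The same applies to the $\beta_j$, so all bands of $\Sigma^+$ are good.

By the same argument with the signs reversed, and by Lemma \ref{braid}, all half-twists of $S_1^+,S_2^+,S_3^+$ in $D^+\cup\Sigma^-$ lie in $G$. Now build $\Sigma^-$ from $D^-\cup S_1\cup S_2\cup S_3$ by attaching bands. For each band, a half-twist of $S_1^+$ and $S_2^+$ through it lies in $G$. So do all braids of the six anchors in $D^+\cup D^-$. Conjugating by such a braid shows that the band is good. The first claim now follows from Lemma \ref{braid}, and the second from transitivity on arcs.
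\end{proof}

\subsection*{Construction of $\rho$}

Let $\Delta=S_1\bsum S_2\bsum S_3$, placed in the interior of $S^*$. A framed subsurface $A$ disjoint from $\Delta$ is called \emph{tame} if $\Delta\bsum A$ is flat for some joining arc. Subsurfaces of tame surfaces are tame.

\begin{lemma}\label{tame} If $A$ is tame, then $\Delta\bsum A$ is flat for every joining arc. If $A$ and $A'$ are tame and disjoint, then their sum along any arc missing $\Delta$ is tame.
\end{lemma}

\begin{proof} By Lemma \ref{glue}, for the first claim it suffices to consider arcs from $A$ to the individual anchors $S_1,S_2,S_3$. The group generated by half-twists outside $A$ is transitive on such arcs starting at a given boundary component. So by Lemma \ref{halftwists}, if one of these arcs gives a flat sum, then all do. Given a second boundary component facing $\Delta$, join the first to $S_1$ and the second to $S_2$ by disjoint arcs. By Lemmas \ref{glue} and \ref{halftwists}, $(S_1\bsum A)\bsum S_2$ is flat, and hence so is $A\bsum S_2$.

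For the second claim, choose an arc from $\Delta$ to $A\bsum A'$. We may assume it ends on $A$. Apply Lemma \ref{glue} to $\Delta\bsum A$ and $A'$, using the first claim for both.
\end{proof}

Choose a nonseparating curve $a\subset S_0$ of winding number $\pm1$, and join it to $\partial S^*$ by an arc missing $\Delta$. This gives a pair of pants in $S^*$ with $a$ and $\partial S^*$ among its boundary curves. We let the arc leave $a$ on the side for which the framing of the pair of pants extends over a disc glued to $a$. Let $\Sigma_1^\circ$ be the union of $\Sigma_1$ and the pair of pants, and let $\widehat\Sigma_1$ be the result of gluing in the disc. We have the pushing homomorphism $P:\pi_1(U\Sigma_1)\to\Gamma(\Sigma_1^\circ)$.

Let $K$ be the largest normal subgroup of $\pi_1(U\Sigma_1)$ contained in $P^{-1}(G)$. It has finite index. Define $\rho:\pi_1(U\Sigma_1)\to Q$ to be the quotient by $K$.

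\begin{lemma}\label{compatible} Every tame annulus $A\subset\Sigma_1$ is compatible with $\rho$.
\end{lemma}

\begin{proof} A collar of $a$ is tame. By Lemma \ref{tame}, so is its sum with any tame annulus in $\Sigma_1^\circ$ along any arc. Filling in the disc turns this sum into a framed annulus, and the sum contains parallel annuli on both sides of the disc. So tameness is preserved when a framed annulus slides across the disc. It follows that every framed annulus in $\widehat\Sigma_1$ which is isotopic to $A$ and contains the disc becomes tame when the disc is removed.

Let $(\widehat A,\varphi)$ be such an annulus, and let $v$ generate the kernel of $\varphi$ on $\pi_1(U\widehat A)$. For any $w\in\pi_1(U\Sigma_1)$, the framed annulus $P(w)\widehat A$ is again of this kind. The element $P(wvw^{-1})$ is supported in it and preserves its framing, so it lies in $G$. Hence $v\in K$.
\end{proof}

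A collar of $\partial\Sigma_1$, framed as in $S^*$, is tame. By Lemma \ref{compatible} and van Kampen's theorem, $\rho$ extends to $\pi_1(U\Sigma)$ in such a way that $S^*$ is compatible with it. The next lemma is a converse to Lemma \ref{compatible}.

\begin{lemma}\label{converse} If $A\subset\Sigma_1$ is compatible with $\rho$, then $S^*\bsum A$ is flat.
\end{lemma}

\begin{proof} Choose a curve $b_0\subset S^*$ which crosses $a$ once and meets the pair of pants in a single arc. Twisting about $a$, we make it admissible, so that $T_{b_0}\in G$. Build $S^*\bsum A$ from $S^*$ by attaching disjoint bands. For each band, let $v$ be a simple loop of the disc through that band, lifted parallel to the framing. Then $\rho(v)=1$, so $P(v)\in G$, and $P(v)$ preserves the framing. Hence $P(v)(b_0)$ is an admissible curve which runs once through the band and whose twist lies in $G$. Apply Theorem \ref{input} i).
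\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}] i) An element of $\Gamma(\Sigma_1)$ commutes with $T_e$, so it lies in $G$ if it fixes $x$. In that case it preserves $K$. Therefore the $\Gamma(\Sigma_1)$-orbit of the kernel of $\bar\rho$ on $\pi_1(\Sigma_1)$ has at most $N$ elements.

If the curve $f(b)$ of (T3) passes, then the union of $S^*$ and its modification is flat by Theorem \ref{input} i). This union contains a tame annulus in $\Sigma_1$ whose core is freely homotopic to $f(t)u$. Here $u$ belongs to a set of at most $2^n$ loops which does not depend on $f$. By Lemma \ref{compatible}, $\bar\rho(f(t))=\bar\rho(u)^{-1}$. Since $\theta$ is small, Lemma \ref{subgroup} applies to $\Sigma^+$. It gives a block of genus at least $g/5$ on which the image of $\bar\rho$ has order at most $2^{n+1}$. By Lemma \ref{anchors}, $\Sigma_1$ contains at least $g/6$ disjoint handles on which $\bar\rho$ is trivial.

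The rest of $\Sigma_1$ maps onto $\bar Q$. Cut a trivial handle along a nonseparating curve and push one of the two holes around a loop in the rest. This gives the dual generator of the handle an arbitrary value in $\bar Q$, and does not change the values on the other generators. Doing this for every handle produces at least $q^{g/6}$ distinct kernels. Hence $q\leq N^{6/g}$.

By \eqref{order}, $\log(2|Q|)/g$ is now as small as we like. The second inequality follows from Proposition \ref{classification} ii), applied to the closed surface of genus $g-28$ obtained by capping $\Sigma_1$.

ii) Consider the embedded copies $V$ of the framed block $S^*$ which are compatible with $\rho$. By Lemma \ref{anchors}, every block of genus $\lfloor g/4\rfloor$ contains one. If $V$ is disjoint from $S^*$, then $S^*\bsum V$ is flat by Lemma \ref{converse}. So $S^*$ and $V$ are interchanged by an element of $G$ preserving $\rho$. By Lemma \ref{connected}, such elements of $G$ act transitively on all the copies. Consequently Lemmas \ref{compatible} and \ref{converse} hold with any copy $V$ in place of $S^*$.

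A nonseparating curve $c$ with $\rho(\tilde c)=1$ is disjoint from some $V$. An annulus around $c$ with winding number zero is compatible, hence flat, and so $T_c\in G$. Thus $\T(\rho)\subset G$, and ii) follows from \eqref{24}.

iii) Let $f\in H$ and $\rho'=\rho\circ f^{-1}$. Everything above holds for $\rho'$ with $fGf^{-1}$ in place of $G$, and with the same point $x$. Applying Lemma \ref{anchors} to the pair $(\rho,\rho')$, we find a copy $V$ compatible with both. Let $e'\subset V$ correspond to $e$. By the transitivity in ii), each of $G$ and $fGf^{-1}$ is the group of elements acting on $\langle T_{e'}\rangle x$ as a power of $T_{e'}$. So the two groups are equal.

For a curve $c$ disjoint from $V$, we have $\bar\rho(c)=1$ if and only if the sum of $V$ and some framed annulus around $c$ is flat. The same holds for $\bar\rho'$. Both maps vanish on $V$, and every mod $p$ homology class of its complement is represented by a curve. If $\bar Q$ is an elementary abelian $p$-group, the two kernels are therefore equal.
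\end{proof}

\section{Periodic elements and the proof of Theorem \ref{C}}

In this section $\rho$ is a homomorphism from $\pi_1(U\Sigma)$ onto a finite group $Q$, and $g\geq C\log(2|Q|)$. We identify homology and cohomology of surfaces by Poincar\'e duality.

\begin{lemma}\label{modr} Suppose $r$ is even. Let $F$ be a block of genus at most $g/2$ on which $\bar\rho$ is trivial, so that $\rho$ defines a framing mod $r$ on $F$. Then every $f\in\Gamma(F)$ preserving this framing mod $r$ lies in $\T(\rho)$.
\end{lemma}

\begin{proof} By Lemma \ref{anchors}, we may enlarge $F$ by a compatible anchor. The compatible framings of $F$ form a torsor under $rH^1(F;\Z)$. The parity of a winding number is the same for all of them. Taking band sums with curves in the anchor, we see that $H_1(F)$ is spanned by nonseparating curves $\gamma$ of even winding number.

Pushing a handle around a loop which crosses $\gamma$ once preserves the homology class of $\gamma$ and changes its winding number by $\pm2$. So for any compatible framing there is a curve homologous to $\gamma$ with winding number $r$. Its twist lies in $\T(\rho)$ and changes the framing by $\pm r[\gamma]$. Hence $\T(\rho)\cap\Gamma(F)$ is transitive on compatible framings. We may thus assume that $f$ preserves a compatible framing extending that of the anchor, and Theorem \ref{input} i) applies.
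\end{proof}

\begin{prop}\label{periodic} Let $p\geq5$ be a prime dividing neither $g-1$ nor the order of $[\bar\rho]$. Suppose \eqref{RH} has a solution with $s\geq4$ and $h>\Omega(q)$. Then $\T(\rho)$ contains an element of order $p$.
\end{prop}

\begin{proof} If $r$ is odd, replace $\rho$ by its product with a framing mod $2$. This does not change $\bar\rho$ and can only shrink $\T(\rho)$. So we assume $r$ is even. By \eqref{order}, $p\nmid r$. We may also replace $\rho$ by any member of its $\Gamma_g$-orbit.

\smallskip
\emph{Step 1: a symmetric model for $\bar\rho$.} Let $Y$ be a closed surface of genus $h$, and let $z_1,\dots,z_s$ be points in a disc $D\subset Y$. Choose $m_j\in\Z/p\setminus\{0,-1\}$ with sum zero and $m_1=m_2=1$. This is possible because every residue is a sum of two allowed values. Let $\pi:\Sigma\to Y$ be the cyclic cover of degree $p$ with monodromy $m_j$ at $z_j$ which is trivial outside $D$. It has genus $g$ by \eqref{RH}. Let $\tau$ generate its deck group.

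Write $[\bar\rho]=p\xi$. By Proposition \ref{classification} i), there is an epimorphism $\sigma:\pi_1(Y)\to\bar Q$ of class $\xi$ which is trivial on a handle $Y_0$ disjoint from $D$. Then $\sigma\pi_*$ is an epimorphism of class $[\bar\rho]$. By Proposition \ref{classification} ii), after changing $\sigma$ by an automorphism of $\bar Q$, we may assume $\bar\rho=\sigma\pi_*$.

\smallskip
\emph{Step 2: making $\rho$ symmetric.} Take the point over $z_s$ as base point. The lifts of $\bar\rho$ to homomorphisms $\pi_1(U\Sigma)\to Q$ with the given value on $\zeta$ form a torsor under $H^1(\Sigma;\Z/r)$, on which $\tau$ acts affinely. As $p\nmid r$, there is a $\tau$-invariant lift $\rho_0$ with
\[\rho-\rho_0\in(1-\tau)H^1(\Sigma;\Z/r).\]

Let $Z$ be a sum of the $p$ handles over $Y_0$. The group $(1-\tau)H_1(\Sigma)$ lies in the span of $H_1(Z)$ and of nonseparating curves $c$ which avoid these handles and have $\bar\rho(c)=1$. Indeed, we can use curves in $\pi^{-1}(D)$, and unions of two lifts of an arc from $z_1$ to $z_2$ which runs once along a standard generator of $\pi_1(Y)$ outside $Y_0$.

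Given such a $c$, join two of the $p$ handles in its complement. Take the band sum of $c$ with a curve in the resulting block, chosen so that the sum has winding number $1$ mod $r$ for the current lift. Its twist changes the lift by $\pm[c]$ modulo $H_1(Z)$. Repeating this, we arrange that $\rho$ and $\rho_0$ agree outside $Z$.

The Arf invariant of $\rho_0$ on $Z$ is the sum of $p$ equal contributions, and $p$ is odd. Changing $\rho_0$ in the same way on all $p$ handles, we keep it invariant and make this Arf invariant equal to that of $\rho$. By Theorem \ref{input} iii), an element of $\Gamma(Z)$ now takes $\rho$ to $\rho_0$. So we may assume that $\rho$ is $\tau$-invariant.

\smallskip
\emph{Step 3: lifts of braids.} Let $D'\subset Y$ be any disc containing $z_1$ and exactly one other branch point $z_j$. Since $m_1+m_j\neq0$, its preimage $F$ is a block of genus $(p-1)/2\leq g/2$, and $\bar\rho$ is trivial on $F$. There is only one $\tau$-invariant framing mod $r$ on $F$, because
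\[H^1(F;\Z/r)^\tau=H^1(D';\Z/r)=0.\]
A braid in $D'$ preserving the monodromy lifts to an element of $\Gamma(F)$ commuting with $\tau$. The lift preserves the invariant framing, and so lies in $\T(\rho)$ by Lemma \ref{modr}.

\smallskip
\emph{Step 4: the deck transformation.} Remove from $Y$ a small disc $D_*$ without branch points, and let $\omega$ be the braid which pushes $z_1$ once around $\partial D_*$. In the complement of $D_*$ and $z_2,\dots,z_s$, this loop has the form
\[[a_1,b_1]\cdots[a_h,b_h]\,x_2\cdots x_s.\]
Here $x_j$ is a simple loop around $z_j$, and the $a_i,b_i$ lie in a block containing $z_1,z_2$ and no other branch point. The push along the product of commutators is a null-homologous braid on $z_1,z_2$, hence a product of half-twists. Thus $\omega$ is a product of braids as in Step 3. Its lift $\tilde\omega$ which is the identity over $D_*$ therefore lies in $\T(\rho)$.

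On the other hand, $\omega$ is supported in a disc containing $D_*$ and $z_1$ and no other branch point. The preimage of this disc is a disc, so the lift of $\omega$ supported in it is isotopic to the identity. That lift permutes the preimages of $D_*$ by a nontrivial deck transformation. Hence $\tilde\omega$ is isotopic to a nontrivial power of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}] Take $\rho$ and $q$ from Theorem \ref{structure}. By \eqref{order}, we have $g\geq C\log(2|Q|)$ when $\varepsilon$ is small and $g$ is large. If $p^2\nmid q$, then the Sylow $p$-subgroups of $\bar Q$ are cyclic, so $H_2(\bar Q;\Z)$ has no $p$-torsion. Proposition \ref{periodic} gives an element of order $p$ in $\T(\rho)$. Since $p\nmid24$, it lies in $H$.
\end{proof}

\section{Torsion-free subgroups and the proofs of Theorems \ref{A} and \ref{B}}

By Nielsen's theorem, an element of prime order $p$ in $\Gamma_g$ is represented by a homeomorphism $\tau$ of order $p$. The genus $h$ of $Y=\Sigma/\tau$ and the number $s$ of fixed points satisfy \eqref{RH}.

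\begin{lemma}\label{linear}\leavevmode
\begin{enumerate}
\item If $p$ is odd, then $\tau$ does not fix pointwise an isotropic subspace of $H^1(\Sigma;\F_2)$ of dimension greater than $h$.
\item If $p\geq5$ and $p\nmid g-1$, then $\tau$ preserves no nondegenerate plane in $H^1(\Sigma;\F_p)$.
\item For any $p$, the map $\tau$ does not fix four classes in $H^1(\Sigma;\Z/p^2)$ with invertible Gram matrix.
\end{enumerate}
\end{lemma}

\begin{proof} For odd $p$, the invariants in $H^1(\Sigma;\F_2)$ form the symplectic space $H^1(Y;\F_2)$. This proves i).

Put $L=H^1(\Sigma;\Z_p)$. The extension of $\Z/p$ by $\pi_1(\Sigma)$ gives an exact sequence
\[0\to H^1(Y;\Z_p)\to L^\tau\to H^2(\Z/p;\Z_p)=\Z/p,\]
in which the last map vanishes if $\tau$ has a fixed point. Classes pulled back from $Y$ pair to multiples of $p$.

In ii), equation \eqref{RH} forces $s>0$, so the pairing on $L^\tau$ is divisible by $p$. As $L$ is self-dual, it has no trivial direct summand. The other indecomposable $\Z_p[\Z/p]$-lattices are the group ring and the cyclotomic integers over $\Z_p$ \cite{Rei}. So all Jordan blocks of $\tau$ on $L/p$ have size $p$ or $p-1$. An invariant nondegenerate plane would be a direct summand of dimension $2<p-1$.

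For iii), suppose $y\in L$ and $(\tau-1)y=p^2w$. Then $w$ has norm zero, so $pw=(\tau-1)w'$ for some $w'$, and $y-pw'$ is invariant. Hence classes fixed mod $p^2$ reduce mod $p$ into the image of $L^\tau$. This image has an isotropic subspace of codimension at most one, so the pairing on it has rank at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}] The nondegenerate planes form one orbit, of size $p^{2g-2}(p^{2g}-1)/(p^2-1)<p^{4g}$. Their stabilizers have no $p$-torsion by Lemma \ref{linear} ii). It suffices to show that a subgroup $H$ of index at most $p^{4g}$ without $p$-torsion preserves such a plane.

Theorem \ref{structure} applies and gives $q\leq p^{24}$. Choose $4\leq s\leq p+3$ with $s\equiv2-2g\bmod p$. Then \eqref{RH} has an integer solution $h\geq g/p-p>\Omega(q)$. By Proposition \ref{periodic}, $p$ divides the order of $[\bar\rho]$. So the Sylow $p$-subgroups of $\bar Q$ are not cyclic. Moreover, the inequality $q^{2g-O(\log p)}\leq p^{4g}$ gives $q<2p^2$. Hence $\bar Q=(\Z/p)^2$ and $[\bar\rho]\neq0$. The pullback of $H^1(\bar Q;\F_p)$ is then a nondegenerate plane, and $H$ preserves it by Theorem \ref{structure} iii).
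\end{proof}

For an odd prime $p$, let $0\leq s_p<p$ be the residue of $2-2g$, and let $h_p\in\Z$ be the solution of \eqref{RH} with $s=s_p$. Every element of order $p$ has quotient genus at most $h_p$. For integers $k\geq1$ put
\[\Lambda(k)=k\log2+2\sum_{p\,:\,h_p\geq k}\log p.\]

\begin{lemma}\label{minimum} We have $\min_k\Lambda(k)=\big(4\sqrt{2-2^{3/4}}+o(1)\big)\sqrt g$.
\end{lemma}

\begin{proof} We use the following consequence of \cite[Theorem 9]{GR}. For fixed $0<a<b$ and a fixed integer $j\neq0$,
\[\sum_{a\sqrt m<p\leq b\sqrt m}e^{2\pi ijm/p}\log p=o(\sqrt m)\qquad\text{as }m\to\infty.\]
Take $m=2g-2$. By Weyl's criterion, the numbers $s_p/p$ become equidistributed in $[0,1]$ for primes in any such range. Now $h_p=g/p-s_p/2+O(1)$. For fixed $\lambda>0$, the prime number theorem therefore gives
\[\frac1{\sqrt g}\sum_{h_p\geq\lambda\sqrt g}\log p\ \longrightarrow\ \psi(\lambda)=\int_0^{1/\lambda}\min\Big(1,\frac{2(1-\lambda x)}{x^2}\Big)\,dx.\]
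By monotonicity, the convergence is uniform on compact subsets of $(0,\infty)$.

Let $y>0$ solve $y^2=2(1-\lambda y)$. Then
\[\psi(\lambda)=2y+2\lambda\log(\lambda y),\qquad\psi'(\lambda)=2\log(\lambda y),\]
and $\lambda y$ increases from $0$ to $1$ with $\lambda$. So $\lambda\log2+2\psi(\lambda)$ has its minimum where $\lambda y=2^{-1/4}$, and the minimum is $4y=4\sqrt{2-2^{3/4}}$. Large $\lambda$ are excluded by the first term of $\Lambda$. Small $\lambda$ are excluded by monotonicity of the second term, since $2\psi(\lambda)\to4\sqrt2$ as $\lambda\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}] Let $k$ minimize $\Lambda$, so that $k\leq g$ for large $g$. Consider the intersection of the following subgroups:
\begin{itemize}
\item the pointwise stabilizer of an isotropic subspace of dimension $k$ in $H^1(\Sigma;\F_2)$;
\item the stabilizer of a nondegenerate plane mod $p$, for each $p\nmid6(g-1)$ with $h_p\geq k$;
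\item the stabilizer of four classes mod $p^2$ with invertible Gram matrix, for each $p\mid6(g-1)$.
\end{itemize}
It is torsion-free by Lemma \ref{linear}. The three kinds of subgroups have index at most $2^{2gk}$, $p^{4g}$ and $p^{16g}$, respectively. Hence
\[\log I(g)\leq2g\min\Lambda+O(g\log g).\]

Conversely, let $H$ be torsion-free of index $I(g)$. By the upper bound, Theorem \ref{C} applies and gives $\log q=O(\sqrt g)$. Put $k=\Omega(q)+1$. If $h_p\geq k$, then $p^2\mid q$ unless $p=3$ or $s_p\leq3$. The exceptional primes divide $(2g-2)(2g-1)2g(2g+1)$, so they contribute $O(\log g)$ to $\Lambda(k)$. The number $q$ has $o(\sqrt g)$ distinct prime divisors. After the squares $p^2$ are removed from $q$, there remain $k-o(\sqrt g)$ prime factors, each at least $2$. Thus $\log q\geq\Lambda(k)-o(\sqrt g)$, and
\[\log I(g)\geq(2g-O(\sqrt g))\log q\geq2g\min\Lambda-o(g^{3/2}).\]
The theorem now follows from Lemma \ref{minimum}.
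\end{proof}

\section{An Example: $\Gamma_{1000}$ and a comparison with level $3$}

Let $g=1000$. Then $s_{19}=16$ and $h_{19}=46$, and $h_p\leq999/p+1<45$ for $p\geq23$. So fixing an isotropic subspace of dimension $47$ mod $2$ removes the torsion of every prime order $p\geq19$. The primes $5,7,11,13,17$, whose product is $85085$, are removed by nondegenerate planes. The primes $2$ and $3$ are removed by Lemma \ref{linear} iii). We obtain
\[I(1000)\leq2^{94000}\cdot85085^{4000}\cdot6^{16000}<10^{61000},\]
whereas the level $3$ subgroup has index greater than $10^{954000}$.

\end{document}
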